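\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,latexsym}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{problem}{Problem}

\newcommand{\A}{{\bf A}}
\newcommand{\C}{{\bf C}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\wG}{\widehat G}
\newcommand{\wH}{\widehat H}
\newcommand{\wT}{\widehat T}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\Lift}{\operatorname{Lift}}
\newcommand{\Gal}{\operatorname{Gal}}

\begin{document}

\title[Automorphic Induction from Maximal Tori]
{\bf Automorphic Induction from Maximal Tori of Quasi-Split Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we prove new cases of Langlands functoriality for an arbitrary quasi-split group $G$ over a number field. Let $T$ be a maximal torus of $G$ which splits over a Galois extension of prime power degree. We show that a unitary Hecke character of $T$ lifts to a cuspidal representation of $G$, provided that at one place of large residue characteristic the torus is unramified and elliptic, and the character is tame and in general position. Under a similar condition at one place, we show that a Galois representation with nilpotent image in the dual group of a split group is automorphic. To do so we iterate endoscopic transfer, and we use the regular nilpotent orbit to rule out cancellation in the trace formula.
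\end{abstract}

\maketitle \baselineskip=18pt

\section{\bf Introduction}

In this paper we construct cuspidal representations of a quasi-split group $G$ from Hecke characters of its maximal tori. The $L$ group of a maximal torus $T$ embeds in the $L$ group of $G$. Hence the Langlands conjectures predict that every automorphic character of $T$ lifts to an automorphic representation of $G$. We refer to this lift as automorphic induction. It is a basic source of cusp forms whose Hecke eigenvalues are known explicitly, and it is closely tied to the reciprocity conjecture for Galois representations with nilpotent image.

For $GL_2$ the construction goes back to Hecke and Maass. See \cite{J-L} and \cite{L-L}. For $GL_n$ and a cyclic extension it was carried out in \cite{Kaz} under local conditions, and in \cite{A-C} in general. The last reference also proves that nilpotent Galois representations with values in $GL_n(\C)$ are automorphic. For orthogonal, symplectic and unitary groups one can combine these results with the classification in \cite{A3} and \cite{Mo}. No such classification is available for a general group, for example for $F_4$, $E_6$, $E_7$ or $E_8$.

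We prove automorphic induction for every quasi-split group and every torus which splits over a Galois extension of prime power degree, under a regularity condition at a single place. We also prove the corresponding statement for nilpotent Galois representations. These are Theorems \ref{th2} and \ref{th3}, and both follow from Theorem \ref{th1}. As far as we know, this is the first such result which is valid for all types. We emphasize that we do not remove the local condition, that we do not treat tori such as the Coxeter torus of $E_8$, and that we do not determine the lift at the remaining ramified places.

The natural tool is the stable trace formula. However, a maximal torus is usually not an endoscopic group of $G$. One has to pass through a chain of groups, each one endoscopic for a central extension of the previous one, and nothing is known about the discrete spectrum of the intermediate groups. In particular, many representations, of several endoscopic groups, may give the same Satake parameters in $G$, and their contributions could cancel. Our main point is to choose the test functions so that all these contributions are nonnegative. At the ramified places we use functions whose Fourier transforms are supported near the regular nilpotent orbit. Such a function is a projector, and we show that each of its transfers is a nonnegative combination of projectors. The representation produced at one step then has exactly the properties needed for the next step.

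Several of the ideas we use are known. The use of one place to remove terms from the stabilization goes back to Kottwitz \cite{Ko1}. The projectors are those of Rodier \cite{R}. The comparison of regular nilpotent terms under transfer is Shahidi's approach to the generic packet conjecture \cite{Sha}, as developed in \cite{Kon} and \cite{V2}. Our central extensions play the role of the groups between $SL_2$ and $GL_2$ in \cite{L-L}. We also mention that Arthur's stabilization of the trace formula assumes the weighted fundamental lemma. This is proved for split groups in \cite{C-L}, and in general in the recent preprint \cite{HD}. That preprint is the only unpublished result on which we depend.

In section 2 we state the results, and in section 3 we list the facts we need from the theory of endoscopy. The local test functions are introduced in section 4. In section 5 we formulate the inductive statement and construct the central extensions, and in section 6 we compare the trace formulas and prove Theorem \ref{th1}. The positivity at the ramified places is stated in Lemma \ref{lem2}, and its proof is given in the last section.

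\section{\bf The Basic Setup}

Let $F$ be a number field, $\A$ its ring of adeles and $W_F$ its Weil group. Let $G$ be a connected quasi-split reductive group over $F$, and let $Z$ be its connected center. We write ${}^LG=\wG\rtimes W_F$, and $Z(\wG)$ for the center of $\wG$. We fix a nontrivial character $\psi$ of $F\backslash\A$ and an $F$-pinning of $G$. These determine a Whittaker datum, and the word generic always refers to this datum. The pinning also determines a hyperspecial subgroup $K_v$ of $G(F_v)$ for almost all $v$.

By a parameter we mean an $L$ homomorphism $\phi:W_F\to{}^LG$ whose projection to $\wG$ is bounded. It determines a unitary character $\omega_\phi$ of $Z(F)\backslash Z(\A)$. We say that $\phi$ is {\sl toral} if its image normalizes a given maximal torus $\wT$ of $\wG$. In this case $W_F$ acts on $\wT$ through a finite Galois group $\Gamma=\Gal(E/F)$, and we take $E$ to be as small as possible. Let $\Sigma$ denote the set of roots of $\wT$ in $\wG$. We will impose the following condition:
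\begin{equation}\label{fixed}
\operatorname{Hom}(\Z\Psi,\C^\times)^\Gamma\ne 1\quad
\text{for every nonempty $\Gamma$ stable subset $\Psi\subset\Sigma$.}
\end{equation}
Here $\Z\Psi$ is the lattice spanned by $\Psi$. Our local condition is the following.

\begin{definition}\label{def1}
Let $w$ be a finite place at which $G$ is unramified. A toral parameter $\phi$ is regular at $w$ if, after multiplying $\phi_w$ by a cocycle with values in $Z(\wG)$, the following hold. It is trivial on wild inertia, it maps inertia into $\wT$, the centralizer in $\wG$ of the image of inertia is $\wT$, and Frobenius has finitely many fixed points on $\wT/Z(\wG)$.
\end{definition}

Up to the central twist, these are the local parameters studied in \cite{D-R}. Notice that $E/F$ is then unramified at $w$. We study the following case of functoriality.

\begin{problem}
Given a toral parameter $\phi$, construct an automorphic representation $\Pi$ of $G(\A)$ such that, for almost all $v$, the representation $\Pi_v$ is unramified with parameter $\phi_v$.
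\end{problem}

We say that such a representation is attached to $\phi$. Since $\phi$ is bounded, it is tempered at almost all places. We prove

\begin{theorem}\label{th1}
There is a constant $p_0$, depending only on $\dim G$ and $[F:{\bf Q}]$, with the following property. Let $\phi$ be a toral parameter which satisfies \eqref{fixed}, and which is regular at one place $w$ of residue characteristic greater than $p_0$. Then there is a cuspidal representation $\Pi$ of $G(\A)$ attached to $\phi$. Moreover, $\Pi_w$ belongs to the $L$ packet of $\phi_w$, and for $v|\infty$ the representation $\Pi_v$ is generic and has the infinitesimal character of $\phi_v$.
\end{theorem}

We derive two consequences. Let $T$ be a maximal $F$-torus of $G$, and let $j:{}^LT\to{}^LG$ be an embedding as constructed in \cite{L-S} section 2.6. It is unramified at almost all places. By \cite{L2}, a unitary character $\theta$ of $T(F)\backslash T(\A)$ comes from a parameter $\phi_\theta:W_F\to{}^LT$. Suppose that $T$ is unramified at $w$ and that $\theta_w$ has depth zero. Then $\phi_\theta$ maps a generator of tame inertia to an element of $\wT$. We say that $\theta_w$ is in general position if the stabilizer of this element in the absolute Weyl group is trivial.

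\begin{theorem}\label{th2}
Assume that $T$ splits over a Galois extension of $F$ of prime power degree. Assume that there is a place $w$ of residue characteristic greater than $p_0$ such that $T$ and $j$ are unramified at $w$, the torus $T/Z$ is anisotropic over $F_w$, and $\theta_w$ has depth zero and is in general position. Then there is a cuspidal representation of $G(\A)$ attached to $j\circ\phi_\theta$.
\end{theorem}

\begin{proof}
The centralizer of an element of $\wT$ with trivial stabilizer in the Weyl group is $\wT$. Hence $j\circ\phi_\theta$ is regular at $w$. The group $\Gamma$ is an $\ell$-group for some prime $\ell$, and so it fixes a nontrivial element of $\operatorname{Hom}(\Z\Psi,\mu_\ell)$. Thus \eqref{fixed} holds.
\end{proof}

\begin{theorem}\label{th3}
Assume that $G$ is split. Let $\rho:\Gal(\overline F/F)\to\wG$ be a continuous homomorphism whose image is nilpotent and normalizes $\wT$. Assume that $\rho$ is tamely ramified at a place $w$ of residue characteristic greater than $p_0$, that the image of the inertia group at $w$ has centralizer $\wT$, and that the image of the decomposition group has finite centralizer modulo $Z(\wG)$. Then there is a cuspidal representation of $G(\A)$ attached to $\rho$.
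\end{theorem}

\begin{proof}
Let $P$ be the image of $\rho$, and let $x$ generate the image of inertia. Then $x\in\wT$, and $\rho$ is regular at $w$. Let $B$ be the image of $P\cap\wT$ in $\operatorname{Hom}(\Z\Psi,\C^\times)$. No root is trivial on $x$, and hence $B\ne1$. The group $B$ is a normal subgroup of a quotient of $P$. Since this quotient is nilpotent, $B$ meets its center nontrivially. Thus \eqref{fixed} holds.
\end{proof}

We illustrate this with the split group of type $E_8$. Given a quadratic extension $E/F$, it has a maximal torus $T$ which is a product of eight copies of the norm one torus of $E$. Here $\Gamma$ acts on $\wT$ by inversion. The nontrivial fixed points are involutions, whose centralizers have type $D_8$ or $E_7\times A_1$. Thus $T$ is not an endoscopic group. It is anisotropic at every place $w$ which is inert in $E$. When the residue field is large, most depth zero characters of the compact group $T(F_w)$ are in general position, and each of them extends to a character of $T(F)\backslash T(\A)$. By Theorem \ref{th2}, for almost all inert $w$, every such extension lifts to a cuspidal representation of $E_8$.

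\section{\bf The Relevant Facts from Endoscopy}

We use the transfer factors of \cite{L-S}, with the Whittaker normalization of \cite{K-S} section 5.3. Since the Whittaker datum is global, their product is the canonical adelic transfer factor. Characters and orbital integrals are multiplied by the square root of the absolute value of the Weyl discriminant, so the transfer factors have absolute value one.

Our test functions on $G$ transform under $Z$ by the inverse of a fixed unitary character $\omega$. The group $Z$ embeds in the center of every endoscopic group $G'$, and the transfer factor determines the corresponding character $\omega'$ of $Z$. Representations of $G$ and of $G'$ are understood to have these characters on $Z$. If the derived group $G_{der}$ is simply connected, then by \cite{L1} every endoscopic datum comes from an embedding ${}^LG'\to{}^LG$, which we take to be bounded. Changing the embedding multiplies the transfer factor by a character of $G'$.

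{\bf 1)}\ Transfers of functions exist, and the fundamental lemma holds for the spherical Hecke algebra. See \cite{W}, \cite{N} and \cite{H2}. A spherical function has transfer zero to a ramified endoscopic datum. We write $\Lift$ for the map on stable distributions which is dual to the transfer.

{\bf 2)}\ For an irreducible representation $\pi$ over a local field, let $\Wh(\pi)$ be one if $\pi$ is generic and zero otherwise. We extend $\Wh$ linearly to virtual characters. If $\Theta'$ is a stable virtual character of $G'$, then $\Lift\Theta'$ is a virtual character of $G$, and
\begin{equation}\label{wh}
\Wh(\Lift\Theta')=\Wh(\Theta').
\end{equation}
Over an archimedean field this follows from \cite{She} section 11, which shows that the generic member of a tempered packet occurs in the lift with coefficient one. Indeed, every stable virtual character is a combination of characters induced from essentially tempered packets, and both sides of \eqref{wh} are compatible with parabolic induction. Over a $p$-adic field see \cite{A1} Theorem 6.2 for the first assertion, and \cite{Sha} section 9, \cite{Kon} and \cite{V2} for \eqref{wh}. In this case we will use \eqref{wh} only for one unitary principal series $\Theta'$.

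{\bf 3)}\ Suppose that $\phi$ is regular at $w$. Assume that the residue characteristic is large in terms of $\dim G$ and the absolute ramification index of $F_w$. Then \cite{D-R} attaches to $\phi_w$ a finite set $\Pi(\phi_w)$ of supercuspidal representations, the sum of whose characters is stable. They are the representations attached by Deligne--Lusztig induction to the pairs, consisting of an unramified elliptic torus and a character of it, in one stable conjugacy class. Two properties follow from this description. First, multiplying $\phi_w$ by a central cocycle twists the packet by the corresponding character of $G(F_w)$. This defines the packet for all the central twists allowed in Definition \ref{def1}. Second, let $G^+\to G$ be a surjection of unramified groups whose kernel is a central torus, and let $\phi_w^+$ be the composition of $\phi_w$ with ${}^LG\to{}^LG^+$. Then $\Pi(\phi_w^+)$ consists of the constituents of the pullbacks of the members of $\Pi(\phi_w)$.

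Suppose that $\phi_w$ comes from a parameter $\phi^H_w$ of the same kind for an unramified endoscopic group $H$. Let $\Theta^H$ be the sum of the characters in $\Pi(\phi_w^H)$. The main theorem of \cite{Ka} states that
\begin{equation}\label{kal}
\Lift\Theta^H=\sum_{\pi\in\Pi(\phi_w)}a_\pi\Theta_\pi,\qquad |a_\pi|=1.
\end{equation}
It is stated there for tame parameters and an unramified embedding. Central twists only multiply the terms by characters, so \eqref{kal} holds in our setting as well.

{\bf 4)}\ Let $\lambda$ be an infinitesimal character of $G(F_\infty)$, and let $I^G_\lambda$ be the corresponding part of the discrete part of the trace formula. The stabilization is the identity
\begin{equation}\label{stab}
I^G_\lambda(f)=\sum_{G'}\iota(G,G')\,S^{G'}_\lambda(f').
\end{equation}
See \cite{A2}, \cite{A3} sections 3.2 and 3.3, and \cite{M-W2} chapter X. The sum is over the elliptic endoscopic data of $G$, and $f'$ is a transfer of $f$. The numbers $\iota(G,G')$ are positive, and $\iota(G,G)=1$. The distribution $S^{G'}_\lambda$ is stable. It collects the infinitesimal characters of $G'$ which lie over $\lambda$, and it is defined inductively by the same identity for $G'$. Only finitely many elliptic data are unramified outside a given finite set of places. If one local component of $f$ is a combination of supercuspidal matrix coefficients, then
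\begin{equation}\label{cusp}
I^G_\lambda(f)=\sum_\Pi m(\Pi)\tr\Pi(f).
\end{equation}
Here $\Pi$ runs over the cuspidal representations with infinitesimal character $\lambda$, and $m(\Pi)$ is the multiplicity. For functions of a fixed level this sum is finite.

\section{\bf On Some Local Test Functions}

In this section we assume that $G_{der}$ is simply connected. We say that a function is {\sl positive} if its trace in every irreducible unitary representation is nonnegative.

We start with the place $w$, and we keep the notation of \eqref{kal}. For a supercuspidal representation $\pi$, let $f_\pi$ be the complex conjugate of a diagonal matrix coefficient, normalized so that $\tr\pi(f_\pi)=1$. Its trace in every other irreducible representation is zero. Its orbital integrals are equal to $\overline\Theta_\pi$ on the regular elliptic set, and they vanish on the other regular classes. Here we give $T(F_w)/Z(F_w)$ volume one for every elliptic torus $T$. Define
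\begin{equation}\label{fw}
f_w=\sum_{\pi\in\Pi(\phi_w)}\overline a_\pi f_\pi .
\end{equation}

\begin{lemma}\label{lem1}
Let $G'$ be an endoscopic datum of $G$ over $F_w$. Then $f_w$ has a transfer $f'_w$, possibly zero, which is a combination with nonnegative coefficients of functions $f_\tau$ with $\tau$ supercuspidal. The transfer of $f'_w$ to every proper endoscopic datum of $G'$ is zero. If $G'=H$, then $\tr\tau(f'_w)>0$ for all $\tau\in\Pi(\phi^H_w)$.
\end{lemma}

\begin{proof}
By \eqref{kal}, the orbital integrals of $f_w$ are equal to $\overline{\Lift\Theta^H}$ on the elliptic set, and they vanish elsewhere. Let $\gamma'\in G'(F_w)$ be strongly $G$-regular. The stable orbital integral of a transfer at $\gamma'$ must vanish unless $\gamma'$ corresponds to an elliptic stable class of $G$. In that case it must be equal to
\begin{equation}\label{orth}
\sum_{\delta}\Big(\sum_\gamma\Delta_{G'}(\gamma',\gamma)\overline{\Delta_H(\delta,\gamma)}\Big)\overline{\Theta^H(\delta)} .
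\end{equation}
Here $\gamma$ runs over the conjugacy classes in this stable class, and $\delta$ over the stable classes of $H$ which correspond to it.

The classes $\gamma$ form a torsor under a finite abelian group, and each of the two transfer factors transforms by a character of this group. Hence the inner sum is zero unless the two characters agree. This happens exactly when there is an isomorphism $\alpha:G'\to H$ of endoscopic data which takes $\gamma'$ to $\delta$. See \cite{A1} section 2. The Whittaker normalized factors depend only on the isomorphism class of the datum and on the embedding of $L$ groups. Thus $\Delta_{G'}(\gamma',\gamma)=\mu_\alpha(\gamma')\Delta_H(\alpha\gamma',\gamma)$ for a unitary character $\mu_\alpha$ of $G'(F_w)$. Let $n(\gamma')$ be the number of conjugacy classes in the stable class of $\gamma'$. The number of classes $\gamma$ is a constant multiple of $n(\gamma')$. We deduce that \eqref{orth} is a positive constant times
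$$n(\gamma')\sum_\alpha\mu_\alpha(\gamma')\overline{\Theta^H(\alpha\gamma')},$$
where $\alpha$ runs over the finite, possibly empty, set of classes of such isomorphisms.

Therefore we may take $f'_w$ to be a positive multiple of $\sum_\alpha\sum_\tau f_{\mu_\alpha^{-1}\otimes(\tau\circ\alpha)}$, where $\tau$ runs over $\Pi(\phi^H_w)$. This proves the first and the last assertions. Since $\Theta^H$ is stable, the orbital integrals of $f'_w$ are constant on stable classes, and they vanish off the elliptic set. On an elliptic stable class, the transfer factor of a proper datum of $G'$ transforms by a nontrivial character. The second assertion follows.
\end{proof}

Next let $v$ be any finite place. Write $k=F_v$, and let $\varpi$ be a uniformizer. Write $\g={\mathfrak z}\oplus\g_0$, where ${\mathfrak z}$ and $\g_0$ are the Lie algebras of $Z$ and $G_{der}$. By \cite{R}, \cite{M-W1} and \cite{V1}, there is a regular nilpotent orbit in $\g_0^*(k)$ whose coefficient in the local character expansion of every irreducible $\pi$ is a fixed positive multiple of $\Wh(\pi)$. Fix an element $Y$ of this orbit. Let $L$ be a lattice in $\g_0(k)$. For large $n$ the set $\exp(\varpi^{2n}L)$ is a group, and
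\begin{equation}\label{type}
\exp X\mapsto\psi_v(\varpi^{-2n}Y(X))
\end{equation}
is a character of it. We say that a representation of $G(k)$ has {\sl type} $(L,n)$ if it contains this character.

\begin{lemma}\label{lem2}
Let $L$ be a lattice in $\g_0(k)$. There are functions $f_{v,n}$ on $G(k)$, defined for large $n$, with the following properties.

{\bf a)}\ If $\pi$ is irreducible and $\tr\pi(f_{v,n})\ne0$, then $\pi$ has type $(L,n)$.

{\bf b)}\ Let $G'$ be an endoscopic datum of $G$ over $k$. For all large $n$, the function $f_{v,n}$ has a positive transfer $f'_{v,n}$ to $G'$.

{\bf c)}\ Given $G'$, there is a lattice $L'$ in $\g'_0(k)$ such that the following holds. Fix a character of the connected center of $G'$ which extends $\omega'$. For all large $n$, we have $\tr\tau(f'_{v,n})>0$ for every irreducible $\tau$ which has this central character and has type $(L',n)$.
\end{lemma}

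We prove this lemma in section 7. Notice that in part {\bf b)} the lower bound on $n$ does not depend on the representation. This is essential, since the set of representations which occur in the trace formula grows with $n$.

\section{\bf On Some Central Extensions}

We first formulate the statement which will be proved by induction. In this section and the next one, $\phi$ is a toral parameter which satisfies \eqref{fixed} and is regular at $w$. We assume that the residue characteristic of $w$ is large enough for section 3 part {\bf 3)} to apply to all the groups which occur.

\begin{definition}\label{def2}
We say that $\phi$ is realizable if the following holds for every sufficiently large finite set $S$ of finite places different from $w$. Given lattices $L_v\subset\g_0(F_v)$ for $v\in S$, for all large $n$ there is a cuspidal representation $\Pi$ of $G(\A)$ such that

{\bf a)}\ For finite $v\notin S\cup\{w\}$, $\Pi_v$ is the $K_v$ spherical representation with parameter $\phi_v$.

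{\bf b)}\ $\Pi_w\in\Pi(\phi_w)$.

{\bf c)}\ For $v\in S$, $\Pi_v$ has type $(L_v,n)$.

{\bf d)}\ For $v|\infty$, $\Pi_v$ is generic and has the infinitesimal character of $\phi_v$.

{\bf e)}\ The group $Z(\A)$ acts on $\Pi$ by $\omega_\phi$.
\end{definition}

If $G$ is a torus, then $\phi$ is realizable by \cite{L2}. In general, $\phi$ need not factor through any proper endoscopic group. This happens, for example, when $G=GL_n$. The next proposition removes this difficulty. Given a surjection $G^+\to G$ whose kernel is a central torus, we have $\wG\subset\wG^+$, and we let $\phi^+$ denote the resulting parameter of $G^+$. It is toral with respect to $\wT^+=\wT\cdot Z(\wG^+)$, with the same roots.

\begin{proposition}\label{prop1}
Assume that $G$ is not a torus. There is a surjection $G^+\to G$, whose kernel is a central torus split by $E$, such that

{\bf 1)}\ The derived group of $G^+$ is simply connected.

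{\bf 2)}\ Some element of $\wT^+$ which is not central in $\wG^+$ commutes with the image of $\phi^+$.

{\bf 3)}\ If $\phi^+$ is realizable, then $\phi$ is realizable.

\noindent The dimension of $G^+$ is bounded in terms of $\dim G$ and $[E:F]$.
\end{proposition}

\begin{proof}
Notice that $G$ splits over $E$, and that any such $\phi^+$ satisfies \eqref{fixed} and is regular at $w$. We first take a $z$-extension of $G$ whose kernel is a power of $\operatorname{Res}_{E/F}{\bf G}_m$. It is surjective on points over $F$ and over each $F_v$, and by condition {\bf e)} the representations in Definition \ref{def2} descend to $G$. Hence we may assume that $G_{der}$ is simply connected. Let $C=G/G_{der}$. Then $Z(\wG)=\widehat C$.

By \eqref{fixed} with $\Psi=\Sigma$, the group $\Gamma$ fixes a nontrivial element of $\wT/\widehat C$. Lift it to $s\in\wT$. Then $z(\sigma)=\sigma(s)s^{-1}$ is a cocycle of $\Gamma$ with values in $\widehat C$, and
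\begin{equation}\label{twist}
z\cdot\phi=s^{-1}\phi\,s .
\end{equation}
Let $X=X^*(C)$. The exponential sequence identifies $H^1(\Gamma,\widehat C)$ with $H^2(\Gamma,X)$. Let $I_\Gamma$ be the augmentation ideal of $\Z[\Gamma]$. For every subgroup $\Gamma'$ of $\Gamma$, the group $H^1(\Gamma',I_\Gamma)$ is generated by the class of the cocycle $\sigma\mapsto\sigma-1$. The splitting module of $z$, see \cite{A-T}, is an extension of $\Gamma$ lattices
$$0\to X\to X^+\to I_\Gamma\to0$$
whose connecting map takes this generator of $H^1(\Gamma,I_\Gamma)$ to $z$. Let $D$ be the torus with character lattice $X^+$. It maps onto $C$, with kernel $Z^+=\operatorname{Res}_{E/F}{\bf G}_m/{\bf G}_m$. Define
$$G^+=G\times_C D .$$
This is a central extension of $G$ by $Z^+$, with derived group $G_{der}$. The center of $\wG^+$ is $\widehat D$. By construction $z$ becomes a coboundary in $\widehat D$, say $z(\sigma)=\sigma(r)r^{-1}$. Then $sr^{-1}$ is fixed by $\Gamma$, and it is not central. This proves {\bf 1)} and {\bf 2)}.

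To prove {\bf 3)}, let $G_v^\sharp$ be the image of $G^+(F_v)$ in $G(F_v)$. The quotient $G(F_v)/G^\sharp_v$ embeds in the cokernel of $D(F_v)\to C(F_v)$. The characters of this cokernel are given by the kernel of
$$H^1(W_{F_v},\widehat C)\to H^1(W_{F_v},\widehat D).$$
Let $\Gamma_v$ be the decomposition group. The kernel is the image of the $\Gamma_v$ invariants in the dual torus of $Z^+$. Hence it lies in $H^1(\Gamma_v,\widehat C)=H^2(\Gamma_v,X)$, and it is equal to the image of $H^1(\Gamma_v,I_\Gamma)$. In other words, it is generated by $z_v$. Thus, two irreducible representations of $G(F_v)$ whose restrictions to $G^\sharp_v$ have a common constituent differ by a power of the character attached to $z_v$.

Let $G^\sharp$ be the image of $G^+(\A)$ in $G(\A)$. It is an open normal subgroup. It contains the adelic points of the unipotent radicals of the parabolic subgroups. It also contains $Z(\A)$, since by \eqref{twist} the character attached to $z_v$ is trivial on $Z(F_v)$. The group $H^1(F,Z^+)$ is a subgroup of the Brauer group of $F$, and so it injects into $\prod_vH^1(F_v,Z^+)$. It follows that $G(F)\cap G^\sharp$ is the image of $G^+(F)$.

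Now let $\Pi^+$ be as in Definition \ref{def2} for $\phi^+$, where $S$ contains the places which ramify in $E$. By condition {\bf e)}, it is trivial on $Z^+(\A)$. Hence its vectors are functions on $(G(F)\cap G^\sharp)\backslash G^\sharp$ which transform under $Z(\A)$ by $\omega_\phi$. Extend them to $G(F)G^\sharp$ by left invariance, and then to $G(\A)$ by zero. We obtain cusp forms on $G(\A)$. Therefore, there is a cuspidal representation $\Pi$ of $G(\A)$ whose restriction to $G^\sharp$ contains $\Pi^+$.

Conditions {\bf c)}, {\bf d)} and {\bf e)} pass from $\Pi^+$ to $\Pi$. By section 3 part {\bf 3)}, the representation $\Pi^+_w$ occurs in the pullback of a member of $\Pi(\phi_w)$. Hence $\Pi_w\in\Pi(z_w^i\phi_w)$ for some $i$, and by \eqref{twist} this packet is $\Pi(\phi_w)$. Similarly, let $v\notin S\cup\{w\}$ be finite. Then $\Pi^+_v$ occurs in the pullback of the spherical representation with parameter $\phi_v$. Hence $\Pi_v$ is the spherical representation with parameter $z_v^i\phi_v$ for some $i$, and this parameter is conjugate to $\phi_v$.
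\end{proof}

\section{\bf Comparing the Trace Formulas}

Assume now that $G_{der}$ is simply connected, and that a noncentral element $s\in\wT$ commutes with the image of $\phi$. Let $\wH$ be the identity component of the centralizer of $s$. The element $s$ and the group $\wH\cdot\phi(W_F)$ define an endoscopic datum $H$. Since $Z(\wH)\subset\wT$, it is elliptic over $F_w$, and hence also over $F$. Fix an embedding $\xi:{}^LH\to{}^LG$, and write $\phi=\xi\circ\phi^H$.

The parameter $\phi^H$ is toral, with the same action of $\Gamma$ on $\wT$. Its roots form a proper subset of $\Sigma$, so it satisfies \eqref{fixed}. It is also regular at $w$. Indeed, the datum is unramified at $w$. By \cite{H1} Lemma 6.1 it has an unramified embedding over $F_w$, and this embedding differs from $\xi_w$ by a cocycle with values in $Z(\wH)$.

\begin{proposition}\label{prop2}
If $\phi^H$ is realizable, then $\phi$ is realizable.
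\end{proposition}

\begin{proof}
Take $\omega=\omega_\phi$, and let $\lambda$ be the infinitesimal character of $\phi$ at infinity. For the datum $H$, the character $\omega'$ is the restriction of $\omega_{\phi^H}$ to $Z(\A)$. Let $S$ be large enough for Definition \ref{def2} to apply to $\phi^H$. Assume also that $G$, $H$, $\xi$, $\phi$ and the Whittaker datum are unramified at the finite places outside $S\cup\{w\}$. Fix lattices $L_v$ for $v\in S$. We apply identity \eqref{stab} to
$$f=f_\infty\cdot f_w\cdot\prod_{v\in S}f_{v,n}\cdot h .$$
Here $f_\infty$ is an arbitrary element of the archimedean Hecke algebra, $f_w$ is given by \eqref{fw}, the functions $f_{v,n}$ are given by Lemma \ref{lem2}, and $h$ is a spherical function at the remaining places.

Only the finitely many data $G'$ which are unramified at the remaining places can contribute. Take $n$ so large that Lemma \ref{lem2} applies to all of them. For each $G'$ we use the transfer
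$$f'=f'_\infty\cdot f'_w\cdot\prod_{v\in S}f'_{v,n}\cdot h',$$
where $f'_w$ and $f'_{v,n}$ are as in Lemmas \ref{lem1} and \ref{lem2}, and $h'$ is given by the fundamental lemma. If the embedding of ${}^LG'$ is ramified at one of the remaining places, then $h'$ is a spherical function times a character. In all cases the trace of $h'$ in an irreducible representation is either zero for all $h$, or is the value of the Satake transform of $h$ at the image of the parameters of that representation.

A proper elliptic datum of $G'$ is still proper over $F_w$. By Lemma \ref{lem1}, the transfer of $f'$ to it is zero. Hence identity \eqref{stab} for $G'$ gives $S^{G'}_\lambda(f')=I^{G'}_\lambda(f')$. Using \eqref{cusp} for $G$ and for each $G'$, we obtain
\begin{equation}\label{main}
\sum_\Pi m(\Pi)\tr\Pi(f)=\sum_{G'}\iota(G,G')\sum_\tau m(\tau)\tr\tau(f').
\end{equation}
Here $\Pi$ and $\tau$ are cuspidal, and their infinitesimal characters are equal to $\lambda$ or lie over $\lambda$.

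For fixed $n$, the representations in \eqref{main} belong to finite sets which do not depend on $f_\infty$ or on $h$. They give finitely many families of Satake parameters for $G$. Choose $h$ whose Satake transform is one at the family given by $\phi$, and zero at the other families. Define
$$\Theta=\sum_\Pi m(\Pi)\tr\Pi_w(f_w)\prod_{v\in S}\tr\Pi_v(f_{v,n})\ \Theta_{\Pi_\infty},$$
$$\Theta_{G'}=\sum_\tau m(\tau)\tr\tau_w(f'_w)\prod_{v\in S}\tr\tau_v(f'_{v,n})\ \Theta_{\tau_\infty},$$
where the sums are now restricted to the representations in which $h$, respectively $h'$, has trace one. These are virtual characters of $G(F_\infty)$ and $G'(F_\infty)$. The virtual character $\Theta_{G'}$ is stable, since $\Theta_{G'}(f'_\infty)=S^{G'}_\lambda(f')$ for every $f'_\infty$. Identity \eqref{main} states that $\Theta=\sum_{G'}\iota(G,G')\Lift\Theta_{G'}$. Applying \eqref{wh}, we deduce that
\begin{equation}\label{pos}
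\Wh(\Theta)=\sum_{G'}\iota(G,G')\Wh(\Theta_{G'}).
\end{equation}

The functions $f'_w$ and $f'_{v,n}$ are positive. Hence each $\Theta_{G'}$ is a nonnegative combination of irreducible characters, and every term on the right hand side of \eqref{pos} is nonnegative. Consider the term $G'=H$. Let $L'_v$ be the lattices given by Lemma \ref{lem2} part {\bf c)}. Since $\phi^H$ is realizable, for all large $n$ there is a cuspidal representation $\tau$ of $H(\A)$ as in Definition \ref{def2}, relative to these lattices. Its character on the connected center is $\omega_{\phi^H}$, which does not depend on $n$. By Lemmas \ref{lem1} and \ref{lem2}, for all large $n$ it contributes to $\Theta_H$ with a positive coefficient. Since $\tau_\infty$ is generic, we have $\Wh(\Theta_H)>0$.

Thus $\Wh(\Theta)>0$. Hence some $\Pi$ with $\Pi_\infty$ generic has a nonzero coefficient in the sum which defines $\Theta$. It satisfies conditions {\bf a)}, {\bf d)} and {\bf e)} by construction, condition {\bf b)} by \eqref{fw}, and condition {\bf c)} by Lemma \ref{lem2} part {\bf a)}.
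\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
We show that $\phi$ is realizable, by induction on the number of roots. If $\Sigma$ is empty, then $G$ is a torus. Otherwise, let $G^+$ be as in Proposition \ref{prop1}. By parts {\bf 1)} and {\bf 2)} of that proposition, the construction of this section applies to $\phi^+$, and gives an endoscopic group with fewer roots. By induction and Proposition \ref{prop2}, the parameter $\phi^+$ is realizable. By Proposition \ref{prop1} part {\bf 3)}, so is $\phi$.

It remains to account for $p_0$. The number of steps is at most $|\Sigma|$, and the field $E$ does not grow from one step to the next. The degree $[E:F]$ is bounded in terms of $\dim G$, since $\Gamma$ is a finite group of automorphisms of $X^*(\wT)$. Hence the dimensions of all the groups which occur are bounded in terms of $\dim G$. The residue characteristic of $w$ was used only in section 3 part {\bf 3)}, and so $p_0$ can be chosen as stated.
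\end{proof}

\section{\bf Proof of Lemma \ref{lem2}}

We identify $\g$ with $\g^*$ by a nondegenerate invariant form. This form determines a similar form on the Lie algebra $\g'$ of each endoscopic group. Let ${\mathfrak c}$ and ${\mathfrak c}'$ be the adjoint quotients of $\g$ and $\g'$, and let $\nu:{\mathfrak c}'\to{\mathfrak c}$ be the natural finite map.

Let $\Omega\subset\g(k)$ be the union of the $G(k)$ conjugates of a Kostant section through $Y$. It is an open set of regular elements. The map $\Omega\to{\mathfrak c}(k)$ is a surjective submersion, and each of its fibers is one $G(k)$ orbit. In particular, the orbit of $Y$ is the only nilpotent orbit which meets $\Omega$. Define $Y'$ and $\Omega'\subset\g'(k)$ in the same way.

Choose a lattice $M\subset\g(k)$ which contains $L$, and which is so large that $Y+M^\perp\subset\Omega$. Here $M^\perp$ is the dual lattice with respect to $\psi_v$. Let $\eta$ be the characteristic function of $Y+M^\perp$. Its Fourier transform
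$$\widehat\eta(X)=\int\limits_{\g(k)}\eta(U)\psi_v(-U(X))dU$$
is supported on $M$, where it is a positive multiple of $\psi_v(-Y(X))$. For large $n$ define a function supported on $\exp(\varpi^{2n}M)$ by
\begin{equation}\label{fn}
e_n(\exp X)=\widehat\eta(\varpi^{-2n}X).
\end{equation}
By the Campbell--Hausdorff formula, there is a constant $b$ such that for large $n$
$$\log(\exp X_1\exp X_2)-X_1-X_2\in\varpi^{4n-b}M,\qquad X_1,X_2\in\varpi^{2n}M .$$
Hence, for large $n$, formula \eqref{type} defines a character of the group $\exp(\varpi^{2n}M)$, and $e_n$ is a positive multiple of the projector onto this character. Notice that this argument applies to any fixed coset of a lattice, and does not use that $Y$ is nilpotent. Let $f_{v,n}$ be the function obtained by integrating $e_n$ over $Z(k)$ against $\omega$. It has the same traces as $e_n$ in representations with character $\omega$ on $Z(k)$. This proves part {\bf a)}.

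Next we construct a transfer of $\eta$. Let $\beta$ be the density of the push forward of $\eta(U)dU$ to ${\mathfrak c}(k)$. It is locally constant, compactly supported and nonnegative, and $\beta(0)>0$. Normalize the measures on the maximal tori of $G$ and $G'$ by one invariant volume form on their common abstract Cartan subalgebra. By the Weyl integration formula, at regular semisimple points $\beta$ is a fixed positive multiple of the stable orbital integral of $\eta$. By \cite{Ko2} Theorem 5.1, the Lie algebra transfer factor $\Delta(X',X)$ is constant on the related pairs with $X\in\Omega$. Thus, up to a nonzero constant, a transfer of $\eta$ is a function whose stable orbital integrals are given by $\beta\circ\nu$.

Since $\nu$ is finite, $\beta\circ\nu$ is compactly supported. It is also locally constant and nonnegative, and it is positive at zero. Since $\Omega'\to{\mathfrak c}'(k)$ is a surjective submersion, there is a nonnegative function $\eta'\in C_c^\infty(\Omega')$ whose push forward is $\beta\circ\nu$, and such that $\eta'(Y')>0$. Hence a nonzero multiple of $\eta'$ is a transfer of $\eta$.

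By \cite{W} and \cite{N}, transfer on Lie algebras commutes with the Fourier transform, up to a nonzero constant. The Lie algebra transfer factor is not changed when both variables are multiplied by a square in $k^\times$. Near the identity, the exponential map identifies it with the transfer factor of the group, up to a constant. Define $e'_n$ from $\eta'$ as in \eqref{fn}. We deduce that there is a constant $c\ne0$, independent of $n$, and numbers $b_n>0$, such that $c\,b_ne'_n$ is a transfer of $e_n$ for all large $n$.

We claim that $c>0$. Fix a unitary principal series representation of $G'(k)$, and let $\Theta'$ be its character. It is stable, and $\Wh(\Theta')=1$. By \eqref{wh} we have $\Wh(\Lift\Theta')=1$. For large $n$ we may evaluate $\Lift\Theta'$ on $e_n$ by the local character expansion. The result is a combination of the nilpotent orbital integrals of a dilate of $\eta$ by a square. Such a dilation preserves each nilpotent orbit, so only the orbit of $Y$ contributes. By the choice of $Y$, we obtain $(\Lift\Theta')(e_n)>0$. In the same way $\Theta'(e'_n)>0$. Since $(\Lift\Theta')(e_n)=c\,b_n\Theta'(e'_n)$, the claim follows.

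Let $f'_{v,n}$ be the integral of $c\,b_ne'_n$ over $Z(k)$ against $\omega'$. It is a transfer of $f_{v,n}$. Choose lattices $N'\subset{\mathfrak z}'(k)$ and $L'\subset\g'_0(k)$ so large that $\eta'$ is invariant under $M'^\perp$, where $M'=N'\oplus L'$. Then $\eta'$ is a finite combination, with positive coefficients, of characteristic functions of cosets $Y_i+M'^\perp$, and we may take $Y_1=Y'$. These cosets do not depend on $n$. By the remark following \eqref{fn}, for all large $n$ the function $e'_n$ is a combination, with positive coefficients, of the projectors onto the characters
$$\exp X\mapsto\psi_v(\varpi^{-2n}Y_i(X))$$
of the group $\exp(\varpi^{2n}M')$. Its trace in every admissible representation is therefore nonnegative. This proves part {\bf b)}.

Finally, the form $Y'$ vanishes on ${\mathfrak z}'$, and a given central character is trivial on $\exp(\varpi^{2n}N')$ for large $n$. Hence an irreducible representation which has this central character and has type $(L',n)$ contains the character attached to $Y_1$. Its trace on $f'_{v,n}$ is then positive. This proves part {\bf c)}, and completes the proof of the lemma.

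\end{document}
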